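\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\bE}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\CB}{\mathcal{CB}}
\newcommand{\fD}{\mathfrak f\mathcal D}
\newcommand{\Or}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The little discs freely generate the cyclic operad of balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The round balls in $S^n$ form a cyclic operad. We show that it is freely generated by the little $n$-discs operad $E_n$, among unital cyclic operads whose unary operations are invertible. This classifies all cyclic structures on the operads $E_n\rtimes G$, for every group $G$ of homotopy symmetries of $E_n$. In particular $E_n\rtimes\Aut(E_n)$ is cyclic in an essentially unique way, and Budney's cyclic structure on the framed $2$-discs is the only one. For $n\geq3$, the $p$-completion of $E_n$ is cyclic precisely when the $p$-completion of $S^n$ is a loop space.
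\end{abstract}

\maketitle

\section{Statements and proofs}

Budney \cite{Bud} proved that the framed discs operad $\fD_n=E_n\rtimes\SO_n$ is equivalent to a cyclic operad, his operad $\CB_n$ of conformal balls. The framings cannot simply be dropped, since Getzler and Kapranov had shown by homology that $E_n$ is not cyclic for even $n$ \cite{GK}. Later work has studied the algebras over Budney's structure \cite{MW} and its symmetries \cite{RS,Wil} in dimension two. On the non-cyclic side, $\SO_n$ can be replaced by any group mapping to the group $A_n=\Aut(E_n)$ of homotopy automorphisms \cite{HW,KK}. Such a group comes with no geometry, whereas Budney's construction rests on the conformal geometry of the sphere. We determine all cyclic structures on all of these operads, by showing that the sphere is forced.

Theorem \ref{free} says that a cyclic operad $\bS$ of balls in $S^n$ is freely generated by $E_n$. Its automorphism group $\Gamma_n$ therefore receives a map from $A_n$, and $\Gamma_n/A_n\simeq S^n$. Theorem \ref{class} identifies the space of cyclic structures on $E_n\rtimes G$ with the space of extensions to $\Gamma_n$ of the action of $A_n$ on $G\backslash A_n$. Budney's structure is the one given by $\SO_{n+1}\to\Gamma_n$. Corollary \ref{unique} gives the existence and uniqueness statements of the abstract, and Theorem \ref{prime} treats $E_n$ one prime at a time.

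Throughout, $n\geq1$ and presheaves take values in spaces. Limits, colimits, fibres and mapping spaces are homotopical, except in descriptions of point-set models. Operads are coloured. An operad is \emph{unital} if each colour has a contractible space of nullary operations; we give $E_n$ and $\CB_n$ a single point in arity zero. Cyclic operads carry an involution on their colours, as in \cite{DCH}, and those of \cite{Bud,GK} are the ones with one colour.

The homotopy theory of simplicial operads is that of complete Segal presheaves on the category $\Omega$ of rooted trees with loose ends \cite{CM}. Doherty and Hackney \cite[Theorems A--D]{DH} prove the same for cyclic operads and the category $\Upsilon$ of unrooted trees with at least one loose end. We work with these presheaves. A topological operad gives one by completing its nerve, and a fully faithful, essentially surjective map from the nerve to a complete Segal presheaf is such a completion. Restriction along $\Omega\to\Upsilon$ takes a cyclic operad to its underlying operad, and detects equivalences. Every object of $\Upsilon$ can be rooted, so a presheaf on $\Upsilon$ is a cyclic operad as soon as its restriction is an operad. A \emph{cyclic structure} on an operad $O$ is thus a presheaf on $\Upsilon$ together with an equivalence between its restriction and $O$. These form a space.

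For unital operads the loose ends can be dispensed with. From now on a \emph{tree} is a finite contractible graph with at least one edge. An \emph{arrow} is an oriented edge, $E(T)$ is the set of arrows of $T$, and $e^\dagger$ is the reverse of $e$. The \emph{branch} $T_e$ is the set of vertices on the same side of $e$ as its source. Write $e\leq e'$ if $T_e\subset T_{e'}$. Let $\cT$ be the category of trees, a morphism $\phi\colon T\to T'$ being an order-preserving map $E(T)\to E(T')$ that commutes with $\dagger$.

Given a vertex $v'$ of $T'$, the arrows $e$ with $v'\notin T'_{\phi(e)}$ orient the edges of $T$ so that no vertex has two outgoing arrows. They therefore all point towards one vertex, which we call $\phi^*v'$. Let $\cT_*$ be the category of trees with a chosen leaf $r$, the \emph{root}, and of morphisms with $\phi^*r'=r$. Let $u\colon\cT_*\to\cT$ forget the root. Capping each loose end with a leaf gives functors $c\colon\Omega\to\cT_*$ and $c\colon\Upsilon\to\cT$. The rooted half of the next proposition is a form of Moerdijk's description of unital operads by closed trees \cite{Moe}.

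\begin{prop}\label{closed}
Both functors $c^*$ on presheaves are fully faithful, and their images contain the unital operads and the unital cyclic operads respectively. The space of cyclic structures on a unital operad is the space of extensions of the corresponding presheaf on $\cT_*$ along $u$.
\end{prop}

\begin{proof}
Write an object of $\Upsilon$ as $(T,L)$, where $T$ is the capped tree and $L\neq\emptyset$ is the set of added leaves. A morphism $(T,L)\to(T',L')$ is a $\dagger$-equivariant map $\phi$ on arrows that takes the arrows into each vertex $v\notin L$ to the inward boundary of a subtree of $(T',L')$. This means that the branches of their images are pairwise disjoint and cover $L'$. Disjointness at all vertices says that $\phi$ preserves the order. The covering condition then says that $v\notin\phi^*L'$. So the morphisms are those of $\cT$ with $\phi^*L'\subset L$. Call the identity map $(T,L)\to(T,L')$, for $L'\subset L$, a \emph{capping}.

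For fixed $T$, the objects $(T,L)$ form a poset with an initial object. This poset is a full subcategory of the comma category $c/T$. Its inclusion has a left adjoint, which sends $(T',L',\phi\colon T'\to T)$ to the set of leaves $l$ of $T$ with $\phi^*l\in L'$. This set is non-empty: if $e$ is the arrow leaving a leaf in $L'$, it contains every leaf in $T_{\phi(e)}$. Hence the right Kan extension $c_*Q(T)$ is the limit of $Q$ over this poset. If $Q$ inverts cappings, the limit is $Q(T,L)$ for any $L$, so $c^*c_*Q\to Q$ is an equivalence. As $c^*$ is conservative, it is fully faithful, with image the presheaves that invert cappings. The same argument applies to $\Omega$, with $L$ required to contain the root.

By the Segal condition, an operad is unital exactly when it inverts cappings. A presheaf on $\Upsilon$ inverts cappings exactly when its restriction to $\Omega$ does. The proposition follows.
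\end{proof}

If $T'$ is obtained by subdividing one edge of $T$, the \emph{degeneracy} $T'\to T$ sends both halves to that edge. Call a presheaf on $\cT$ or $\cT_*$ \emph{grouplike} if it inverts degeneracies. A presheaf $Q$ on $\cT$ is grouplike if and only if $u^*Q$ is. A unital operad is grouplike if and only if all its unary operations are invertible. If a presheaf maps to a constant presheaf and all the fibres are grouplike unital operads, then it is one too, because the conditions can be checked fibrewise.

A \emph{ball} is a closed round ball in $S^n$ of radius strictly between $0$ and $\pi$. Let $\cB$ be the space of balls, and let $B^\dagger$ be the closure of the complement of $B$. Write $B<B'$ if $B$ lies in the interior of $B'$, and $B\leq B'$ if $B<B'$ or $B=B'$. Define a presheaf on $\cT$ by
\[
\bS(T)=\{x\colon E(T)\to\cB \mid x\text{ preserves $\leq$ and commutes with }\dagger\}\subset\cB^{E(T)}.
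\]
A point of $\bS(T)$ is a family of round hyperspheres arranged in the pattern of $T$. The M\"obius group acts on $\bS$. Fix $q\in S^n$, with stabiliser $\Or_n\subset\Or_{n+1}$, and identify $S^n\setminus\{q\}$ with $\R^n$ stereographically. Let $\bE\subset u^*\bS$ consist of those $x$ for which $q\notin x(e)$ whenever $e$ points towards the root.

\begin{prop}\label{models}
\begin{enumerate}
\item[(a)] $\bE$ is the operad $E_n$, with its usual $\Or_n$-action.
\item[(b)] The map $\Or_{n+1}\times_{\Or_n}\bE\to u^*\bS$ is an equivalence. In particular $\bS$ is a grouplike unital cyclic operad.
\item[(c)] $\CB_n$ is equivalent as a cyclic operad to the homotopy quotient $\bS_{h\SO_{n+1}}$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $x\in\bE(T,r)$. Orient $T$ towards $r$. At each vertex other than $r$, translate and dilate the outgoing ball to the unit ball of $\R^n$; the incoming balls become a configuration of little discs. This defines an $\Or_n$-equivariant map from $\bE$ to the nerve of $E_n$. It forgets only the outermost ball, which is a contractible choice. Its image consists at each vertex of the configurations without tangencies, together with the identity. Shrinking the discs shows that the map is an equivalence. The nerve is complete since $E_n(1)$ is contractible.

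(b) Let $e$ be the arrow leaving the root. The source is the space of pairs $(q',x)$ with $x\in\bS(T)$ and $q'$ in the interior of $x(e)$. The map forgets $q'$, so it is a bundle with contractible fibres. Thus $u^*\bS$ maps to the constant presheaf $S^n$ with fibre $\bE$.

(c) Let $C$ be the orientation-preserving M\"obius group, $D$ a hemisphere, and $\rho\in C$ Budney's half-turn, so that $\rho D=D^\dagger$. Then $\CB_n(k)$ is the space of $(f_0,\dots,f_k)\in C^{k+1}$ for which the balls $f_iD$ have disjoint interiors, modulo left translation. (Budney normalises $f_0=\rho$.) The tuples with $f_iD\leq(f_jD)^\dagger$ for $i\neq j$ form a cyclic suboperad, and shrinking the balls shows that its inclusion is an equivalence.

The nerve of this suboperad is $F/C$, where $F(T)$ is the space of maps $g\colon E(T)\to C$ such that $g(e^\dagger)=g(e)\rho$ and $e\mapsto g(e)D$ lies in $\bS(T)$. If $T$ has $m$ edges, $F(T)$ is the pullback to $\bS(T)$ of the bundle $C^m\to\cB^m$. So $F(T)/C\simeq F(T)_{hC}$ is the fibre of $\bS(T)_{hC}\to(\cB_{hC})^m$. The space $\cB_{hC}$ is connected, so the map from the nerve to $\bS_{hC}$ is fully faithful and essentially surjective. Finally $\SO_{n+1}\to C$ is an equivalence.
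\end{proof}

We next cover $\bS$ by representable presheaves. The method is the one Lurie uses for the operads of discs in a manifold \cite[\S5.4.5]{HA}. Write $y(T)$ for the presheaf represented by $T$.

A \emph{shell} is an unordered pair of disjoint balls, pictured as the region between them. Two shells are \emph{separated} if $K^\dagger<M$ for some ball $K$ of the first and some ball $M$ of the second. A \emph{system} is a finite non-empty set of pairwise separated shells. It has a dual tree, with one edge for each shell and one arrow $a$ for each ball $K_a$. The shells are the pairs $\{K_a,K_{a^\dagger}\}$, and $a<b$ exactly when $(K_{a^\dagger})^\dagger<K_b$. The sets
\[
U_a=\{B\in\cB\mid K_a<B<(K_{a^\dagger})^\dagger\}
\]
are open and disjoint. We name a system by the union $U$ of these sets, write $T_U$ for its tree, and order systems by inclusion.

Let $\bS_U\subset\bS$ consist of the $x$ with values in $U$. Let $\bS'\subset\bS$ consist of the $x$ for which no $x(e)$ has $q$ on its boundary, and put $\bS'_U=\bS'\cap\bS_U$. Call $U$ \emph{rooted} if $q$ is interior to $K_a$ for an arrow $a$ leaving a leaf of $T_U$. We then take that leaf as the root and put $\bE_U=\bE\cap u^*\bS_U$.

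\begin{lem}\label{pieces}
\begin{enumerate}
\item[(a)] $\bS_U\simeq y(T_U)$.
\item[(b)] The inclusion $\bS'_U\to\bS_U$ is either an equality, or is equivalent to a degeneracy $y(T')\to y(T_U)$.
\item[(c)] If $U$ is rooted, then $\bS'_U=\bS_U$, the presheaf $\bE_U$ is represented by the rooted tree $T_U$, and $u_!\bE_U\to\bS_U$ is an equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For $B\in U_a$ and $B'\in U_b$, the relation $B\leq B'$ holds only if $a\leq b$, and it always holds if $a<b$. Recording which $U_a$ contains each $x(e)$ therefore defines a map $\bS_U\to y(T_U)$. Choose one arrow $a$ on each edge of $T_U$. The fibre over $\phi$ is the product, over these arrows, of the spaces of order-preserving maps $\phi^{-1}(a)\to U_a$.

Project stereographically from an interior point of $K_{a^\dagger}$, and give a Euclidean ball the coordinates (centre, radius) in $\R^{n+1}$. Then $B\leq B'$ exactly when $B'-B$ lies in the convex cone $\{(v,s): |v|<s\}\cup\{0\}$. So each factor is convex. It is non-empty since it contains the constant maps.

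(b) If $q$ is not in the interior of any shell region, then $\bS'_U=\bS_U$. Otherwise it is in exactly one, say the one belonging to $a$. The balls of $U_a$ that do not have $q$ on their boundary form two open sets: $U_a^-$, the balls missing $q$, and $U_a^+$, the balls containing it. Let $T'$ be $T_U$ with $a$ subdivided into $a^-<a^+$. As in (a) we get a map $\bS'_U\to y(T')$ covering $\bS_U\to y(T_U)$.

Only one factor of the fibre over a morphism $\psi$ has changed. It is now the space of order-preserving maps $\psi^{-1}\{a^-,a^+\}\to U_a$ that send $\psi^{-1}(a^\pm)$ into $U_a^\pm$. Take a compact family of such maps. Choose $B_-\in U_a^-$ close to $K_a$ and $B_+\in U_a^+$ close to $(K_{a^\dagger})^\dagger$, so that $B_-<B_+$ and every ball occurring in the family lies between them. The map with values $B_-$ and $B_+$ is a point of the factor. In the coordinates of (a), move the balls in $U_a^\pm$ linearly to $B_\pm$. The balls missing $q$ shrink, those containing $q$ grow, and the order is preserved. This contracts the family, so the factor is weakly contractible.

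(c) A ball in $U_b$ misses $q$ if $b$ points towards the root, and has $q$ in its interior otherwise. So $\bS'_U=\bS_U$, and $\bE_U$ is the preimage under (a) of the morphisms that preserve roots. The last claim follows because $u_!$ takes representables to representables.
\end{proof}

\begin{lem}\label{covers}
The inclusions induce equivalences
\[
\colim_U\bS_U\simeq\bS,\qquad \colim_U\bS'_U\simeq\bS',\qquad
\colim_{U\ \mathrm{rooted}}\bE_U\simeq\bE,\qquad \colim_{U\ \mathrm{rooted}}\bS_U\simeq\bS'.
\]
Moreover the colimit of the presheaf $\bE$ is contractible.
\end{lem}

\begin{proof}
We use Lurie's Seifert--van Kampen theorem \cite[Theorem A.3.1]{HA}. It says that a space is the colimit of a poset-indexed diagram of open subsets, provided that for each point the indices whose subset contains that point form a weakly contractible poset.

Let $x\in\bS(T)$. For small $\epsilon$, the $\epsilon$-neighbourhoods of the hyperspheres $\partial x(e)$ form a system $U_\epsilon$ with $x\in\bS_{U_\epsilon}(T)$. Any system $U$ with $x\in\bS_U(T)$ contains $U_\epsilon$ for all sufficiently small $\epsilon$. So these systems form a codirected poset, which proves the first two equivalences. If $x\in\bE(T,r)$ then $U_\epsilon$ is rooted for small $\epsilon$, which proves the third.

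For the fourth, let $x\in\bS'(T)$ and let $U^1,\dots,U^k$ be rooted systems with $x\in\bS_{U^i}(T)$. Choose $\epsilon$ so that $U_\epsilon\subset U^i$ for all $i$ and the closed shell regions of $U_\epsilon$ miss $q$. Let $W$ be a shell surrounding $q$, so small that it is separated from all the shells in question. Then $U^i\cup W$ and $U_\epsilon\cup W$ are rooted systems, and
\[
U^i\subset U^i\cup W\supset U_\epsilon\cup W .
\]
This contracts the subposet $\{U^1,\dots,U^k\}$ inside the poset of rooted systems containing $x$. Taking $k=0$ shows that this poset is non-empty, so it is weakly contractible.

In the same way, $U^i\subset U^i\cup W\supset W$ shows that the poset of all rooted systems is weakly contractible. Representable presheaves have contractible colimit, so the last claim follows from the third equivalence and Lemma \ref{pieces}(c).
\end{proof}

\begin{thm}\label{free}
For every grouplike presheaf $Q$ on $\cT$, restriction to $\bE\subset u^*\bS$ is an equivalence
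\[
\Map(\bS,Q)\xrightarrow{\ \simeq\ }\Map(\bE,u^*Q).
\]
In particular, $\bS$ is the free unital cyclic operad with invertible unary operations on the operad $E_n$.
\end{thm}

\begin{proof}
The functor $u_!$ preserves colimits, so the two lemmas give
\[
u_!\bE\simeq\colim_{U\ \mathrm{rooted}}u_!\bE_U\simeq\colim_{U\ \mathrm{rooted}}\bS_U\simeq\bS'.
\]
The map in the statement is therefore restriction along $\bS'\subset\bS$. That inclusion is the colimit of the inclusions $\bS'_U\subset\bS_U$. By Lemma \ref{pieces}(b), the functor $\Map(-,Q)$ takes each of these to an equivalence.
\end{proof}

We turn to the classification. Let $R$ be a presheaf. A map $\theta\colon X\to B\!\Aut(R)$ is a diagram of copies of $R$, and we write $R^\theta$ for its colimit. Spaces over $B\!\Aut(R)$ correspond to right $\Aut(R)$-spaces $Z$, by $X=Z_{h\Aut(R)}$. In those terms $R^\theta=Z\times_{\Aut(R)}R$.

For $\theta\colon X\to BA_n$, the presheaf $\bE^\theta$ is the little discs operad with tangential structure $\theta$ \cite[\S2]{KK}. When $X=BG$ we write $\bE^\theta=E_n\rtimes G$. If $G$ acts strictly, this is the semidirect product of Salvatore and Wahl \cite{SW}; see \cite{HW}. The next lemma is a presheaf version of the descriptions of such operads in \cite{HW,KK}.

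\begin{lem}\label{families}
Suppose that $R$ has contractible colimit and that every endomorphism of $R$ is invertible. Put $A=\Aut(R)$. Then $Z\mapsto Z\times_AR$ is fully faithful, and its right adjoint is $\Map(R,-)$.
\end{lem}

\begin{proof}
The adjunction is the universal property of the colimit. Put $X=Z_{hA}$. The presheaf $Z\times_AR$ maps to the constant presheaf $X$ with fibre $R$. Since $R$ has contractible colimit, the space of maps from $R$ to this constant presheaf is $X$. So $\Map(R,Z\times_AR)$ lies over $X$ with fibre $\End(R)=A$. The unit $Z\to\Map(R,Z\times_AR)$ is a map over $X$, and on fibres it is the identity of $A$.
\end{proof}

Horel, Krannich and Kupers proved that every endomorphism of $E_n$ is invertible \cite[Theorem B]{HKK}. Together with Lemma \ref{covers}, this shows that Lemma \ref{families} applies to $\bE$.

Put $\Gamma_n=\Aut(\bS)$. By Theorem \ref{free}, $\bS$ is the reflection of $u_!\bE$ into grouplike presheaves. Reflection is a functor, so there is a homomorphism $A_n\to\Gamma_n$. It is compatible with $\Or_n\to\Or_{n+1}$, because the inclusion $\bE\subset u^*\bS$ is $\Or_n$-equivariant.

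\begin{prop}\label{gamma}
The presheaf $\bS$ satisfies the hypotheses of Lemma \ref{families}, and multiplication $\Or_{n+1}\times_{\Or_n}A_n\to\Gamma_n$ is an equivalence. Hence there is a fibre sequence
\[
S^n\longrightarrow BA_n\longrightarrow B\Gamma_n .
\]
For $n\leq2$, the map $\Or_{n+1}\to\Gamma_n$ is an equivalence.
\end{prop}

\begin{proof}
Theorem \ref{free}, applied to constant presheaves $Q$, shows that $\bS$ and $\bE$ have the same colimit. Theorem \ref{free}, Proposition \ref{models}(b) and Lemma \ref{families} give
\[
\End(\bS)\simeq\Map(\bE,u^*\bS)\simeq\Or_{n+1}\times_{\Or_n}A_n .
\]
Here $(g,\alpha)$ corresponds to the composite of $g$ with the extension of $\alpha$, which is invertible. So $\End(\bS)=\Gamma_n$ and $\Gamma_n/A_n\simeq\Or_{n+1}/\Or_n$.

For $n\leq2$ the map $\Or_n\to A_n$ is an equivalence. For $n=2$ this is Horel's theorem \cite[Theorem 8.5]{Hor}. For $n=1$ it holds because $E_1$ is equivalent to the discrete associative operad, whose automorphisms are the identity and reversal.
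\end{proof}

\begin{thm}\label{class}
The functor $\xi\mapsto\bS^\xi$ is an equivalence from spaces over $B\Gamma_n$ to the full subcategory of cyclic operads whose underlying operad has the form $\bE^\theta$. The underlying operad of $\bS^\xi$ is $\bE^\theta$, where $\theta$ is the pullback of $\xi$ to $BA_n$.

Consequently, for any $\theta\colon X\to BA_n$, the space of cyclic structures on $\bE^\theta$ is equivalent to the space of pairs $(Y,\xi)$ equipped with a cartesian square
\[
\xymatrix{X\ar[r]\ar[d]_\theta & Y\ar[d]^\xi\\ BA_n\ar[r] & B\Gamma_n .}
\]
In particular, for any $G\to A_n$, the space of cyclic structures on $E_n\rtimes G$ is the space of extensions to $\Gamma_n$ of the action of $A_n$ on $G\backslash A_n$.
\end{thm}

\begin{proof}
The functor $Z\mapsto Z\times_{\Gamma_n}\bS$ is fully faithful, by Proposition \ref{gamma} and Lemma \ref{families}. Let $\mathcal E$ be the full subcategory of presheaves on $\cT_*$ of the form $\bE^\theta$. Its objects are grouplike unital operads. By Lemma \ref{families} it is closed under colimits, and $\Map(\bE,-)$ identifies it with the category of $A_n$-spaces.

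By Proposition \ref{models}(b), $\mathcal E$ contains $u^*\bS$. Since $u^*$ preserves colimits, it contains $u^*(Z\times_{\Gamma_n}\bS)$ for every $Z$. In particular $Z\times_{\Gamma_n}\bS$ is a grouplike cyclic operad. By Theorem \ref{free}, the $A_n$-space corresponding to its underlying operad is
\[
\Map\bigl(\bE,u^*(Z\times_{\Gamma_n}\bS)\bigr)\simeq\Map(\bS,Z\times_{\Gamma_n}\bS)\simeq Z,
\]
with the action restricted along $A_n\to\Gamma_n$. Restriction of actions corresponds to pullback along $BA_n\to B\Gamma_n$.

Now let $Q$ be any presheaf on $\cT$ with $u^*Q\in\mathcal E$. It is grouplike. Put $Z=\Map(\bS,Q)$ and consider the counit $\varepsilon\colon Z\times_{\Gamma_n}\bS\to Q$. By Lemma \ref{families}, $\Map(\bS,\varepsilon)$ is an equivalence. By Theorem \ref{free}, so is $\Map(\bE,u^*\varepsilon)$. Since $u^*\varepsilon$ is a morphism of $\mathcal E$, it is an equivalence, and therefore so is $\varepsilon$.

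Together with Proposition \ref{closed}, this proves the first paragraph of the theorem. The rest follows by taking the fibre of the forgetful functor over $\bE^\theta$.
\end{proof}

When $X=BG$, the space $Y$ is connected, since $X\to Y$ has fibre $S^n$. So every cyclic structure on $E_n\rtimes G$ has the form $\bS_{hH}$, for a group $H\to\Gamma_n$ with $H/G\simeq S^n$. By Proposition \ref{models}(c), Budney's theorem is the case $H=\SO_{n+1}$.

\begin{cor}\label{unique}
Let $G$ be a subgroup of $A_n$ that is a union of path components. Then the space of cyclic structures on $E_n\rtimes G$ is contractible. In particular:
\begin{enumerate}
\item[(a)] For every $n$, the operad $E_n\rtimes\Aut(E_n)$ has an essentially unique cyclic structure. The resulting cyclic operad is terminal among those of Theorem \ref{class}.
\item[(b)] For $n\leq2$, the space of cyclic structures on $\fD_n$ is contractible. So every cyclic operad whose underlying operad is equivalent to $\fD_n$ is equivalent to $\CB_n$ as a cyclic operad.
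\end{enumerate}
\end{cor}

\begin{proof}
The space $G\backslash A_n$ is homotopy discrete, so an action of a group on it is the same as an action of the group of components. By Proposition \ref{gamma}, $\pi_0A_n\to\pi_0\Gamma_n$ is an isomorphism. For $n\geq2$ this is because $S^n$ is simply connected, and for $n=1$ the map is $\pi_0\Or_1\to\pi_0\Or_2$. The space of extensions in Theorem \ref{class} is therefore contractible. In (a), the corresponding $\xi$ is the identity of $B\Gamma_n$. In (b), $\SO_n$ is the identity component of $A_n\simeq\Or_n$.
\end{proof}

Theorem \ref{free} also applies after completing at a prime $p$, where there are cyclic structures on the unframed operad that come from Sullivan's loop structures on spheres \cite{Sul}. Let $L$ denote Bousfield localisation with respect to $H_*(-;\F_p)$, applied valuewise to presheaves. It preserves finite products, so $L\bE$ is a unital operad, the \emph{$p$-completion} of $E_n$. On simply connected spaces $L$ is $p$-completion, and it preserves fibre sequences of such spaces \cite{BK}.

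\begin{thm}\label{prime}
For $n\geq3$ and any prime $p$, the following are equivalent.
\begin{enumerate}
\item[(i)] The $p$-completion of $E_n$ has a cyclic structure.
\item[(ii)] The $p$-completion of $S^n$ is a loop space.
\item[(iii)] $n=2m-1$, where $m$ divides $p-1$ if $p$ is odd, and $m=2$ if $p=2$.
\end{enumerate}
\end{thm}

\begin{proof}
(i)$\Rightarrow$(ii). If $Q$ is a grouplike presheaf on $\cT$ with $L$-local values, Theorem \ref{free} gives
\begin{equation}\label{pfree}
\Map(L\bS,Q)\simeq\Map(L\bE,u^*Q).
\end{equation}
So $L\bS$ is free on $L\bE$ among such presheaves, and there is a map of monoids $\End(L\bE)\to\End(L\bS)$.

The values of $\bE$ are products of configuration spaces of $\R^n$, up to homotopy, so they are simply connected. By Proposition \ref{models}(b), $u^*L\bS$ therefore maps to the constant presheaf $LS^n$ with fibre $L\bE$. Apply $\Map(L\bE,-)$ and use \eqref{pfree}. Since $\bE$ has contractible colimit, we obtain a fibre sequence
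\[
\End(L\bE)\longrightarrow\End(L\bS)\longrightarrow LS^n ,
\]
whose second map is invariant under precomposition by $\End(L\bE)$. The first map is an isomorphism on $\pi_0$, as $LS^n$ is simply connected. Hence the groups $A=\Aut(L\bE)$ and $\Gamma=\Aut(L\bS)$ satisfy $\pi_0A\cong\pi_0\Gamma$ and $\Gamma/A\simeq LS^n$.

Suppose that $u^*Q\simeq L\bE$. Then $Q$ is grouplike with $L$-local values, so \eqref{pfree} identifies the $\Gamma$-space $\Map(L\bS,Q)$ with $\End(L\bE)$, equivariantly for $A$. Let $Z$ be the union of the components corresponding to $A$. It is preserved by $\Gamma$, since $\pi_0A\cong\pi_0\Gamma$. In the fibre sequence $\Gamma/A\to Z_{hA}\to Z_{h\Gamma}$ the middle term is contractible. So $LS^n\simeq\Omega(Z_{h\Gamma})$.

(ii)$\Rightarrow$(iii). This is classical. A loop structure $LS^n\simeq\Omega Y$ is a connected $p$-compact group. By Dwyer and Wilkerson \cite[Theorem 9.7]{DW}, $H^*(Y;\Z_p)\otimes\mathbb Q$ is then the ring of invariants of a finite reflection group $W\subset\mathrm{GL}_s(\Z_p)$ acting on a polynomial ring with $s$ generators of degree two. It is itself polynomial on $s$ generators. Since $\Omega Y$ is a sphere, $s=1$ and $n+1=2|W|$. The torsion subgroup of $\Z_p^\times$ has order $p-1$ for odd $p$, and order $2$ for $p=2$.

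(iii)$\Rightarrow$(i). We first find a group $H\to\SO_{n+1}$ for which $X=(S^n)_{hH}$ is $\F_p$-acyclic. For $p=2$ take $H=\mathrm{SU}_2$.

For odd $p$ we use Sullivan's group $H=\mu\rtimes W$. Here $\mu\subset\mathrm U_1$ is the discrete group of $p$-power roots of unity, and $W\subset\Z_p^\times=\Aut(\mu)$ has order $m$. Let $H\to\mathrm U_m\subset\SO_{n+1}$ be induced from the tautological character of $\mu$. We have $H^*(B\mu;\F_p)=\F_p[t]$, where $t$ is the first Chern class of that character. Taking $W$-invariants gives $H^*(BH;\F_p)=\F_p[t^m]$. The Euler class of the representation is $\prod_{w\in W}wt$, a unit multiple of $t^m$. By the Gysin sequence, $X$ is $\F_p$-acyclic.

Put $Q=\bS_{hH}$. By Proposition \ref{models}(b), $u^*Q$ maps to the constant presheaf $X$ with fibre $\bE$. This fibration is pulled back from the one for $\SO_{n+1}$, whose base $B\SO_n$ is simply connected. So $\pi_1X$ acts trivially on the homology of the fibres. By the Serre spectral sequence, $\bE\to u^*Q$ is valuewise an $\F_p$-homology equivalence. Thus $L\bE\simeq u^*LQ$, and $LQ$ is a cyclic structure on $L\bE$.
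\end{proof}

For example, the $p$-completion of $E_5$ is cyclic exactly when $p\equiv1\pmod3$, and that of $E_7$ exactly when $p\equiv1\pmod4$.

The value of $\bS$ on a star with $k$ edges is equivalent to the space of configurations of $k$ points in $S^n$. So the homomorphism $A_n\to\Gamma_n$ makes every homotopy automorphism of $E_n$ act on these spaces, compatibly with the cyclic operations. This is close in spirit to the Alexander trick for configuration categories of Boavida de Brito and Weiss \cite[\S8]{BW}, although their result is not used here.

Two questions are left aside. First, we classify up to equivalence of coloured cyclic operads. This covers every one-coloured example, but it forgets the identification of the colour with its dual, and we have not normalised the new examples to have one colour. Second, for $n\geq3$ the group $A_n$ is not known explicitly. Theorem \ref{class} expresses the space of cyclic structures on $\fD_n$ in terms of $A_n\to\Gamma_n$, but we do not decide whether that space is connected.

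\begin{thebibliography}{99}

\bibitem{BW} P.~Boavida de Brito and M.~Weiss, \emph{Spaces of smooth embeddings and configuration categories}, J. Topol. 11 (2018).

\bibitem{BK} A.~K.~Bousfield and D.~M.~Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{Bud} R.~Budney, \emph{The framed discs operad is cyclic}, arXiv:math/0607490.

\bibitem{CM} D.-C.~Cisinski and I.~Moerdijk, \emph{Dendroidal Segal spaces and $\infty$-operads} and \emph{Dendroidal sets and simplicial operads}, J. Topol. 6 (2013).

\bibitem{DH} B.~Doherty and P.~Hackney, \emph{Models for cyclic infinity operads}, arXiv:2506.15622.

\bibitem{DCH} G.~C.~Drummond-Cole and P.~Hackney, \emph{Dwyer--Kan homotopy theory for cyclic operads}, arXiv:1809.06322.

\bibitem{DW} W.~G.~Dwyer and C.~W.~Wilkerson, \emph{Homotopy fixed-point methods for Lie groups and finite loop spaces}, Ann. of Math. 139 (1994).

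\bibitem{GK} E.~Getzler and M.~Kapranov, \emph{Cyclic operads and cyclic homology}, in Geometry, topology and physics, International Press, 1995.

\bibitem{Hor} G.~Horel, \emph{Profinite completion of operads and the Grothendieck--Teichm\"uller group}, Adv. Math. 321 (2017).

\bibitem{HKK} G.~Horel, M.~Krannich and A.~Kupers, \emph{Two remarks on spaces of maps between operads of little cubes}, arXiv:2211.00908.

\bibitem{HW} G.~Horel and T.~Willwacher, \emph{Automorphisms of framed operads}, arXiv:2403.11185.

\bibitem{KK} M.~Krannich and A.~Kupers, \emph{$\infty$-operadic foundations for embedding calculus}, arXiv:2409.10991.

\bibitem{HA} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem{Moe} I.~Moerdijk, \emph{Closed dendroidal sets and unital operads}, Theory Appl. Categ. 36 (2021).

\bibitem{MW} L.~M\"uller and L.~Woike, \emph{Cyclic framed little disks algebras, Grothendieck--Verdier duality and handlebody group representations}, arXiv:2010.10229.

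\bibitem{RS} M.~Robertson and C.~Singh, \emph{Grothendieck--Teichm\"uller symmetries of cyclic operads and tangles}, arXiv:2511.05911.

\bibitem{SW} P.~Salvatore and N.~Wahl, \emph{Framed discs operads and the equivariant recognition principle}, arXiv:math/0106242.

\bibitem{Sul} D.~Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. 100 (1974).

\bibitem{Wil} T.~Willwacher, \emph{Cyclic operads through modules}, preprint, 2024.

\end{thebibliography}

\end{document}
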